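\documentclass[11pt]{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{Le}{Lemma}[section]
\newtheorem{Th}[Le]{Theorem}
\theoremstyle{definition}
\newtheorem{Def}[Le]{Definition}
\newtheorem{Conv}[Le]{Convention}
\theoremstyle{remark}
\newtheorem{Rem}[Le]{Remark}
\newcommand{\I}{\mathbf{i}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\bp}{\bar\partial}
\newcommand{\Isom}{\operatorname{Isom}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title[Spin(7)-metrics asymptotic to Aloff-Wallach cones]{Uniqueness and non-existence of Spin(7)-metrics asymptotic to cones over Aloff-Wallach spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 53C29, Secondary 53C25, 58J50}

\begin{abstract}
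A generic Aloff-Wallach space $N^{k,l}$, $k>l\geq1$, is the link of two $SU(3)$-invariant cones with holonomy Spin($7$). We determine all complete Spin($7$)-manifolds which have one of these cones as a tangent cone at infinity. Neither a symmetry nor a rate of convergence is assumed. If $l\geq2$, there is no such manifold. If $l=1$, there is none for one cone and, up to scale, exactly one for the other, namely the cohomogeneity-one example of Reidegeld and Chi. The main step is a bound for the spectrum of $\ast d$ on the three-forms of the link, whose metric is not normal homogeneous.
\end{abstract}

\maketitle

\section{Introduction}

The first complete metric with holonomy Spin($7$), found by Bryant and Salamon \cite{BS}, is asymptotic to a cone. It is a basic problem to decide which cones arise in this way and from how many manifolds. The corresponding problem has been solved for hyperk\"ahler four-manifolds (see Kronheimer \cite{Kr}), for Calabi-Yau manifolds (see Conlon, Hein \cite{CH}) and for $G_2$-cones with a homogeneous link (see Karigiannis, Lotay \cite{KL}).

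All but two of the simply connected homogeneous links of cones with holonomy Spin($7$) are Aloff-Wallach spaces $N^{k,l}=SU(3)/U(1)_{k,l}$ (see \cite{FKMS}). Here $U(1)_{k,l}$ consists of the matrices $\operatorname{diag}(z^k,z^l,z^{-k-l})$ with $|z|=1$. The space is called \emph{generic} if $k>l\geq1$ are coprime. It then carries two invariant nearly parallel $G_2$-structures, which we call $\varphi^+$ and $\varphi^-$.

Cohomogeneity-one metrics with these principal orbits were studied by Cveti\v{c} et al.\ \cite{Cve} and by Kanno and Yasui \cite{KY}. Reidegeld \cite{Rei} classified the possible singular orbits and proved that the metrics exist near them. In the generic case they live on three orbifolds $M^k$, $M^l$ and $M^{k+l}$, where $M^n$ is an $\R^4/\mathbb{Z}_n$-bundle over $\mathbb{CP}^2$. Chi \cite{Chi} has shown that each of the three carries a complete, asymptotically conical metric of this kind. Lehmann \cite{Leh1} had earlier treated the exceptional space $N^{1,0}$.

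These results assume that the metric is invariant. Without this assumption little is known, even about small deformations. Lehmann \cite{Leh2} has reduced the deformation theory to an eigenvalue problem on the link and has deduced that the Bryant-Salamon metric is locally rigid. He points out that his calculation needs a normal homogeneous link and does not carry over to the Aloff-Wallach examples.

In this article we remove the assumption for all generic $N^{k,l}$. Our main result (Theorem \ref{Main}) is the following. \emph{A complete Spin($7$)-manifold which has the cone over $(N^{k,l},\varphi^\pm)$ as a tangent cone at infinity exists if and only if $l=1$ and the structure is $\varphi^+$. In that case it is unique up to scale, and it is Chi's metric on $M^1$.} We thus obtain a global uniqueness theorem for infinitely many Spin($7$)-manifolds. We also obtain infinitely many cones with full holonomy and simply connected link which do not occur at infinity of any Spin($7$)-manifold. We know of no earlier examples of such cones. For orbifolds we prove that every asymptotically conical filling is $SU(3)$-invariant, and that the cone over $\varphi^+$ has exactly two. The exceptional spaces $N^{1,0}$ and $N^{1,1}$ are not covered.

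The plan of extending the Killing fields of the cone and then classifying invariant metrics is due to Karigiannis and Lotay \cite{KL}; see also Foscolo, Haskins and Nordstr\"om \cite{FHN}. Two obstacles have to be overcome in our setting. First, the cones do have slowly decaying deformations, and we assume no rate. We replace asymptotic expansions by a dimension count. Second, the eigenvalues of $\ast d$ are not given by a Casimir operator. We bound them from below by the weights of Killing fields. Apart from one structure on $N^{2,1}$, this leaves only the trivial and the adjoint representation of $SU(3)$, where we can calculate.

Section \ref{SecPre} fixes our conventions and contains two lemmas on eigenforms. In Section \ref{SecAC} we show how symmetries pass from a cone to a manifold which is asymptotic to it. Section \ref{SecAW} describes the Aloff-Wallach spaces and reduces the eigenvalue problem to a few cases. These are settled in Sections \ref{SecZero} and \ref{Sec21}. The classification follows in Section \ref{SecClass}.

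\section{$G_2$- and $\text{Spin}(7)$-structures}\label{SecPre}

We refer to \cite{Leh2} for the following facts. By a Spin($7$)-manifold or Spin($7$)-orbifold $(M,\Omega)$ we always mean one with $d\Omega=0$. It is Ricci-flat. The four-forms split as $\Lambda^4_1\oplus\Lambda^4_7\oplus\Lambda^4_{27}\oplus\Lambda^4_{35}$, and the last summand consists of the anti-self-dual forms. For a vector field $X$, the form $\cL_X\Omega=d(X\lrcorner\Omega)$ has no component in $\Lambda^4_{27}$. The operator
\[
DX:=\pi_{1\oplus7}(\cL_X\Omega)
\]
can be identified with the Dirac operator. Thus $D^\ast D$ and $DD^\ast$ are multiples of $\nabla^\ast\nabla$, and $DX=0$ holds if and only if $\cL_X\Omega$ is anti-self-dual.

Let $N$ be a compact connected seven-manifold with a $G_2$-structure $\varphi$, and put $\psi=\ast\varphi$. We call $\varphi$ \emph{nearly parallel} if $d\varphi=4\psi$. Equivalently,
\[
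\Omega_C=r^3dr\wedge\varphi+r^4\psi
\]
is closed on the cone $C(N)=(0,\infty)\times N$. We call $\varphi$ \emph{proper} if the cone has holonomy Spin($7$). In that case $\Omega_C$ is the only parallel Spin($7$)-structure of the cone metric, and all Killing fields of $N$ preserve $\varphi$.

The operator $\ast d$ on three-forms is self-adjoint. By an \emph{eigenform} we mean a possibly complex three-form $\alpha\neq0$ with $\ast d\alpha=\mu\alpha$ and $\mu\neq0$. It is coclosed.

\begin{Le}\label{Killing}
Let $\alpha$ be an eigenform and $K$ a Killing field with $\cL_K\alpha=\I\lambda\alpha$, where $\I=\sqrt{-1}$. Then
\[
|\lambda|\int_N|\alpha|^2\leq|\mu|\int_N|K|\,|\alpha|^2 .
\]
\end{Le}

\begin{proof}
Cartan's formula reads $\I\lambda\alpha=\mu\,K\lrcorner\!\ast\!\alpha+d(K\lrcorner\alpha)$. Take the $L^2$-product with $\alpha$. The last term drops out, since $\alpha$ is coclosed.
\end{proof}

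The components of $\alpha$ in $\Lambda^3_1$ and $\Lambda^3_7$ are given by the function $u=\langle\alpha,\varphi\rangle$ and the one-form $Y=\ast(\alpha\wedge\varphi)$.

\begin{Le}\label{Types}
If $\varphi$ is nearly parallel and $\alpha$ is an eigenform, then $\Delta u=(\mu^2-2\mu-8)u$. If $u=0$, then $d^\ast Y=0$ and $\Delta Y=(\mu^2-4)Y$.
\end{Le}

\begin{proof}
The form $\eta=r^{-\mu}\alpha$ on the cone is coclosed, and $d\eta$ is anti-self-dual. Hence $\eta$ is harmonic, and $\Omega_C\wedge\eta$ is harmonic and closed. Its Hodge dual
\[
X=\pm r^{-\mu-3}u\,dr\pm r^{-\mu-2}Y
\]
is harmonic and coclosed. Since $\nabla(r\partial_r)$ is the identity, $X(r\partial_r)=\pm r^{-\mu-2}u$ is a harmonic function. Now recall that $r^bu$ is harmonic if and only if $\Delta u=b(b+6)u$. For coclosed $Y$, the form $r^bY$ is harmonic if and only if $\Delta Y=b(b+4)Y$. Put $b=-\mu-2$.
\end{proof}

\begin{Rem}
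Formulas like those of Lemma \ref{Types} appear in \cite{AS} and \cite{Leh2}. Killing fields have been used to estimate the curl operator in dimension three, for instance by Ghrist and Komendarczyk \cite{GK}.
\end{Rem}

\section{Asymptotically conical manifolds}\label{SecAC}

In this section $(N,\varphi)$ is proper nearly parallel.

\begin{Def}
A complete connected Spin($7$)-orbifold $(M,\Omega)$ is \emph{asymptotically conical with link $N$} if the complement of a compact set can be identified with $(R,\infty)\times N$ in such a way that
\[
r^j|\nabla^j(\Omega-\Omega_C)|\rightarrow0\quad\text{as }r\rightarrow\infty,\text{ for all }j\geq0.
\]
\end{Def}

\begin{Rem}\label{Tangent}
Let $M$ be a complete Spin($7$)-manifold, and let one of its tangent cones at infinity be isometric to $C(N)$. Then $M$ is asymptotically conical in this sense. Indeed, its volume growth is Euclidean \cite{Col}. By Colding and Minicozzi \cite{CM}, a Ricci-flat manifold with Euclidean volume growth has a unique tangent cone at infinity as soon as one of them has a smooth link. The convergence on annuli is smooth, because the metrics are Ricci-flat. The charts of consecutive annuli differ by maps close to isometries of the cone, so they can be glued. Finally, every limit of $\Omega$ is parallel and hence equals $\Omega_C$.
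\end{Rem}

We attach two numbers to $N$, both counted with multiplicity:
\begin{align*}
\nu(N)&:=\text{the number of eigenvalues of $\ast d$ on three-forms in }[-4,0),\\
\nu_0(N)&:=\text{the number of eigenvalues of $\Delta$ on functions in }(0,16).
\end{align*}
Choose $\kappa>4$ such that $\ast d$ has no eigenvalue in $[-\kappa,-4)$, and let $0<\epsilon<\kappa-4$. Let $M$ be asymptotically conical with link $N$.

\begin{Le}\label{Upper}
The exact anti-self-dual four-forms $\sigma$ on $M$ with $|\sigma|=O(r^\epsilon)$ form a space of dimension at most $\nu(N)$.
\end{Le}

\begin{proof}
Put $t=\log r$ and write $\sigma=\chi_t+dt\wedge\alpha_t$ on the end. The form $\chi_t$ is exact on $N$, and $\partial_t\chi_t=d\alpha_t$. Anti-self-duality is conformally invariant. It therefore means that $\alpha_t=-\ast\chi_t+R_t\chi_t$, where the bundle maps $R_t$ tend to zero uniformly and do not depend on $\sigma$. Expand $\chi_t=\sum\chi_\mu$ with $d\ast\chi_\mu=\mu\chi_\mu$, $\mu\neq0$, and set
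\[
E(t)=\sum_{\mu<-4}\frac{\|\chi_\mu\|^2}{|\mu|}-\sum_{\mu\geq-4}\frac{\|\chi_\mu\|^2}{|\mu|}.
\]
We have $|\langle\chi_\mu,dR_t\chi_t\rangle|=|\mu|\,|\langle\chi_\mu,\ast R_t\chi_t\rangle|$. Hence
\begin{align*}
\tfrac12E'-\kappa E\geq{}&\sum_{\mu<-\kappa}\Big(1-\frac{\kappa}{|\mu|}\Big)\|\chi_\mu\|^2+\sum_{-4\leq\mu<0}\Big(\frac{\kappa}{|\mu|}-1\Big)\|\chi_\mu\|^2\\
&+\sum_{\mu>0}\Big(1+\frac{\kappa}{\mu}\Big)\|\chi_\mu\|^2-\|\chi_t\|\,\|R_t\chi_t\|.
\end{align*}
The right-hand side is non-negative for $t\geq t_0$, with $t_0$ independent of $\sigma$. Since $E=O(e^{2(4+\epsilon)t})$, it follows that $E(t)\leq0$ for $t\geq t_0$.

Let $M_t$ be the compact region bounded by $\{\log r=t\}$. As $\sigma$ is exact, Stokes' theorem gives
\[
\sum_\mu\frac{\|\chi_\mu\|^2}{\mu}=\int_{M_t}\sigma\wedge\sigma=-\int_{M_t}|\sigma|^2 .
\]
Suppose that $t\geq t_0$ and that $\chi_\mu=0$ for all $\mu\in[-4,0)$. Then the left-hand side equals $-E(t)\geq0$, so $\sigma$ vanishes on $M_t$. On any finite-dimensional space of forms $\sigma$, the projection to these $\nu(N)$ components is therefore injective for large $t$.
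\end{proof}

\begin{Le}\label{Lower}
The vector fields $X$ on $M$ with $DX=0$ and $|\nabla X|=O(r^\epsilon)$ form a space of dimension at least $\dim\Isom(N)+\nu_0(N)$.
\end{Le}

\begin{proof}
We use the theory of Lockhart and McOwen \cite{LM}. It requires the coefficients of $D$ to converge, but not at any particular rate, and it is unaffected by orbifold points in a compact set. On vector fields of growth $r^b$, the operator $D$ is Fredholm unless $b$ is the degree of a homogeneous solution on the cone. When $b$ crosses such a degree, the index increases by at least the dimension of the space of these solutions. The cokernel is the kernel of $D^\ast$ at growth $r^{-7-b}$.

Decaying solutions of $D$ and $D^\ast$ vanish by the maximum principle. So the index is zero for generic $b\in(-7,-1)$. The Killing fields of $N$ are solutions on the cone of degree one. An eigenfunction $u$ with eigenvalue in $(0,16)$ gives a harmonic function $r^cu$ with $0<c<2$. Its Hessian is symmetric and trace-free, so its gradient is a solution, of degree $c-1$. Hence the index at a generic $b\in(1,1+\epsilon)$ is at least $\dim\Isom(N)+\nu_0(N)$. The bound on $\nabla X$ follows from elliptic estimates.
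\end{proof}

For $X$ as in Lemma \ref{Lower}, the form $\cL_X\Omega$ belongs to the space of Lemma \ref{Upper}. The identity component $G$ of the automorphism group of $(M,\Omega)$ therefore satisfies
\[
\dim G\geq\dim\Isom(N)+\nu_0(N)-\nu(N).
\]
The curvature of $M$ tends to zero and does not vanish identically. Thus $G$ preserves the compact set on which its norm is maximal, and $G$ is compact.

Let $g_n\in G$ and $R_n\rightarrow\infty$. After rescaling by $R_n$, a subsequence of the $g_n$ converges smoothly to an isometry of the cone. Hence $g^\ast r-r=o(r)$, together with the scaled derivatives, uniformly in $g\in G$. Averaging $r$ over $G$ yields an invariant function. Its level sets $\Sigma_c$ are diffeomorphic to $N$ for large $c$. After rescaling, their $G_2$-structures converge smoothly to $\varphi$ and their shape operators to the identity.

The group $G$ acts effectively on $\Sigma_c$. By Ebin's slice theorem \cite{Ebin}, a diffeomorphism close to the identity conjugates this action into $\Isom(N)$. A subalgebra of codimension at most one in a compact Lie algebra contains the commutator subalgebra. We have proved the following.

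\begin{Th}\label{Inherit}
Let $\nu(N)\leq\nu_0(N)+1$, and let $G'$ be a compact connected semisimple group acting isometrically on $N$. Then $G'$ acts by automorphisms on every asymptotically conical Spin($7$)-orbifold with link $N$. For a large $c$ it acts on $\Sigma_c\cong N$ in the given way, and the rescaled $G_2$-structure of $\Sigma_c$ is close to $\varphi$.
\end{Th}

\begin{Rem}
The role of the interval $(-4,0)$ was recognized by Lehmann \cite{Leh2} and by Sol\'e-Farr\'e \cite{SF}, whose Hitchin index counts eigenforms in $\Lambda^3_{27}$. The monotonicity of $E$ is a version of the three-annulus arguments in \cite{CT}.
\end{Rem}

\section{The geometry of the Aloff-Wallach spaces}\label{SecAW}

\begin{Conv}
From now on $N=N^{k,l}$ is generic. The letters $(h,i,j)$ denote a permutation of $(1,2,3)$. Definitions and structure equations written for the indices $1,2,3$ include their cyclic permutations. We often omit the sign $\wedge$. The norm $|\cdot|_0$ on $\mathfrak{su}(3)$ and its dual comes from $-\frac12\operatorname{tr}(XY)$.
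\end{Conv}

Let the Maurer-Cartan form of $SU(3)$ have the diagonal entries $\I\tau_j$ and the entries $\zeta_1,\zeta_2,\zeta_3$ in the positions $(2,3),(3,1),(1,2)$. Put $\rho_1=\tau_2-\tau_3$, $w_j=\frac{\I}{2}\zeta_j\bar\zeta_j$ and $\zeta_1\zeta_2\zeta_3=\cA+\I\cB$. Then
\begin{equation}\label{MC}
\begin{gathered}
d\zeta_1=\bar\zeta_2\bar\zeta_3-\I\rho_1\zeta_1,\qquad d\tau_1=2(w_2-w_3),\\
dw_j=\cB,\qquad d\cA=4(w_2w_3+w_3w_1+w_1w_2).
\end{gathered}
\end{equation}
Let $\theta=\sum c_j\tau_j\neq0$, with $\sum c_j=0$, vanish on $\mathfrak{u}(1)_{k,l}$. Then $d\theta=\sum n_jw_j$ with $n_1=2(c_3-c_2)$. The triple $n$ is a multiple of $(k,l,-k-l)$, and $|\theta|_0^2=\frac16\sum n_j^2$.

Since $N$ is generic, the invariant three-forms are spanned by $\theta w_j$, $\cA$ and $\cB$. Up to a sign, the invariant $G_2$-structures with $d\psi=0$ are
\begin{equation}\label{Phi}
\varphi=\theta\sum a_j^2w_j+a_1a_2a_3\cA,\qquad\psi=\sum_j a_h^2a_i^2w_hw_i-a_1a_2a_3\theta\cB,
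\end{equation}
where $a_j>0$ and $\theta$ is arbitrary as above (see \cite{CMS}). The metric is $\theta^2+\sum a_j^2|\zeta_j|^2$. We set
\[
p_j=\frac{a_j^2}{a_1a_2a_3},\qquad x_j=\frac{n_j}{a_j^2},\qquad r_j=\frac1{a_j^2}=p_hp_i,\qquad s=p_1p_2p_3 .
\]
The relation $\sum n_j=0$ means $\sum p_jx_j=0$. By (\ref{MC}), the equation $d\varphi=4\psi$ is equivalent to $\sum p_j=4$ and $x_h+x_i+4p_j=4$, that is, to
\begin{equation}\label{NP}
\sum p_j=4,\qquad\sum p_j^2=6,\qquad x_j=4p_j-6 .
\end{equation}
Thus the $p_j$ are the roots of $p^3-4p^2+5p=s$. They lie in $[\frac23,2]$, and $s\in[\frac{50}{27},2]$. We have $r_j=1+(p_j-2)^2$ and $n_j=p_jx_j/s$. Newton's identities give
\begin{equation}\label{Sums}
\begin{gathered}
\sum x_j^2=12,\qquad x_1x_2x_3=64s-120,\\
\sum p_j^2x_j^2=112s-200,\qquad\sum p_j^3x_j^2=220s-400 .
\end{gathered}
\end{equation}
Consequently
\[
\frac{n_1n_2n_3}{(\sum n_j^2)^{3/2}}=\frac{s(64s-120)}{(112s-200)^{3/2}} .
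\]
The derivative of the right-hand side has the sign of $56s^2-295s+375$, which is positive for $s\leq2$. The two endpoints give the extreme values of the left-hand side, which belong to $N^{1,1}$. So each of the two directions of $n$ determines exactly one solution of (\ref{NP}). We call it $\varphi^+$ if $n_1n_2n_3>0$ and $\varphi^-$ otherwise. Up to order,
\[
n\sim(k+l,-k,-l)\ \text{ for }\varphi^+,\qquad n\sim(-k-l,k,l)\ \text{ for }\varphi^-,
\]
with a positive factor. Both structures are proper (see \cite{FKMS}, \cite{AS}). In what follows $\varphi$ is one of them. Then
\begin{equation}\label{Small}
\frac{50}{27}<s<2,\qquad a_j<1,\qquad|\theta|_0^2=\frac{56s-100}{3s^2}<1 .
\end{equation}

The vector field $\xi$ dual to $\theta$ is a unit Killing field which commutes with $SU(3)$. A form has \emph{charge} $q$ if $\cL_\xi\alpha=\I q\alpha$. In this case $\delta=q\theta$ is an integral weight which vanishes on $\mathfrak{u}(1)_{k,l}$. The coefficients of $\alpha$ are functions on $SU(3)$. Under right translations, the coefficient of $\zeta_1$ has the weight $\delta+\rho_1$, that of $\bar\zeta_1$ has the weight $\delta-\rho_1$, and so on.

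Write $\alpha=\theta\beta+\gamma$ with horizontal forms $\beta$ and $\gamma$. Let $d_H$ be the horizontal part of $d$, let $\star$ be the horizontal Hodge star, and put $\Theta\beta=\star(d\theta\wedge\beta)$. Then
\begin{equation}\label{Curl}
\ast d\alpha=\theta\,(\Theta\beta+\star d_H\gamma)+\star(\I q\gamma-d_H\beta).
\end{equation}
Each eigenspace of $\ast d$ is a sum of representations with a definite charge. We denote the irreducible representation of $SU(3)$ with highest weight $(m,m')$ by $V_{m,m'}$.

\begin{Le}\label{Reduce}
Suppose that $V$ occurs with charge $q$ in an eigenspace with $\mu\in[-4,0)$. Then one of the following holds.
\begin{enumerate}
\item $q=0$, and $V$ is trivial or adjoint.
\item $(k,l)=(2,1)$, $\varphi=\varphi^+$, the weight $\delta$ is primitive, and $V$ is $V_{1,0}$, $V_{2,0}$, $V_{2,1}$ or the dual of one of them.
\end{enumerate}
\end{Le}

\begin{proof}
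Lemma \ref{Killing} with $K=\xi$ gives $|q|\leq4$. If $\delta$ is $b$ times a primitive weight, then
\[
q^2=\frac{4b^2(k^2+kl+l^2)}{3|\theta|_0^2}.
\]
By (\ref{Small}), $b\neq0$ is possible only for $(k,l)=(2,1)$ and $b=\pm1$. For $\varphi^-$ we have $s<\frac{15}8$, hence $|\theta|_0^2<\frac12$, and this case is excluded too.

Next let $K\in\mathfrak{su}(3)$ be dual to the highest weight of $V_{m,m'}$, and let $\alpha$ be a highest weight vector. By (\ref{Small}), the length of the Killing field is everywhere less than $|K|_0$. Lemma \ref{Killing} yields
\[
\mu^2>\tfrac43(m^2+mm'+m'^2).
\]
Up to duality, only $V_{0,0}$, $V_{1,1}$, $V_{3,0}$ and $V_{1,0}$, $V_{2,0}$, $V_{2,1}$ remain. The weights of the first three lie in the root lattice, those of the others do not. The primitive $\delta$ of $N^{2,1}$ does not lie in the root lattice. It thus suffices to exclude $V_{3,0}$ with $q=0$.

We take $K=\I\operatorname{diag}(2,-1,-1)$, which has the eigenvalue $6\I$ on $V_{3,0}$. At a point of $SU(3)$, let $t_1,t_2,t_3$ be the squared moduli of the entries of the first row. Then $|\zeta_j(K)|^2=9t_ht_i$ and $\theta(K)=3\sum c_jt_j$.

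By Heron's formula, there is a triangle $P_1P_2P_3$ with sides $|P_h-P_i|=a_j$ and area $\frac1{2s}$. Its circumradius is $\frac12$, and the cotangent of its angle at $P_j$ is $2-p_j$. We place the circumcenter at the origin. For $P=\sum t_jP_j$ we then have
\[
\sum_ja_j^2t_ht_i=\tfrac14-|P|^2 .
\]
Consider the affine function with the values $c_j$ at $P_j$. By the cotangent formula and (\ref{Sums}), the squared length of its gradient is
\[
s\sum_j(2-p_j)(c_h-c_i)^2=\frac1{4s}\sum_j(2-p_j)p_j^2x_j^2=1 .
\]
Hence $\sum c_jt_j=\langle P,e\rangle+c_0$ with a unit vector $e$ and a constant $c_0$. It follows that
\[
|K-3c_0\xi|^2=9\big(\tfrac14-|P|^2+\langle P,e\rangle^2\big)\leq\tfrac94,
\]
with strict inequality almost everywhere. Since $q=0$, Lemma \ref{Killing} applies to $K-3c_0\xi$ with $\lambda=6$ and gives $|\mu|>4$.
\end{proof}

\section{Forms of charge zero}\label{SecZero}

\subsection{The trivial representation}\label{Trivial}

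The form $\cB$ is exact. On the forms $\theta\sum F_ja_j^2w_j+G\,a_1a_2a_3\cA$ with constant coefficients, $\ast d$ acts by
\[
F_j\mapsto x_hF_i+x_iF_h+4p_jG,\qquad G\mapsto\sum p_jF_j .
\]
Its characteristic polynomial is
\[
(\mu-4)(\mu^3+4\mu^2-20\mu+400-224s).
\]
The cubic factor is positive at $\mu=\pm4$ and negative at $\mu=0$. Its roots therefore satisfy
\begin{equation}\label{Roots}
\mu_1<-4<\mu_2<0<\mu_3<4 .
\end{equation}

\subsection{The adjoint representation}

Fix $\Xi\in\mathfrak{su}(3)$, $\Xi\neq0$. Let $g^{-1}\Xi g$ have the diagonal entries $\I\eta_j$ and the entries $v_1,v_2,v_3$ in the positions $(2,3),(3,1),(1,2)$. We define real functions and forms by
\[
H_1=\eta_2-\eta_3,\qquad R_j+\I I_j=\bar v_j\zeta_j,\qquad U_1+\I W_1=v_1\zeta_2\zeta_3 .
\]
The $H_j$ sum to zero and span a plane $\cH$, which we equip with the scalar product $\langle H_i,H_j\rangle=3\delta_{ij}-1$. For $F\in\cH$, the equations (\ref{MC}) imply
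\begin{align*}
dF&=2\sum\langle F,H_j\rangle I_j,\qquad dI_j=-(W_1+W_2+W_3),\\
dU_j&=-H_j\cB-2\big(I_hw_i+I_iw_h+I_j(w_h+w_i)\big),\\
dW_j&=H_j\cA+2\big(R_hw_i+R_iw_h-R_j(w_h+w_i)\big),\\
d(R_jw_i)&=2H_jw_iw_j-U_iw_i-U_jw_j,\qquad d(I_jw_i)=W_jw_j-W_iw_i .
\end{align*}
We also have $I_j\cA=-U_jw_j$, $I_j\cB=-W_jw_j$ and $U_j\cA=2R_jw_hw_i$. The Hodge star is given by
\begin{gather*}
\star(w_hw_i)=p_j^2w_j,\qquad\star(U_jw_j)=r_jU_j,\qquad\star(W_jw_j)=r_jW_j,\\
\star\cA=\cB,\qquad\star(R_jw_i)=\frac{p_h}{p_i}I_jw_h,
\end{gather*}
and $\star^2=-1$ on three-forms.

On $\cH$ the Laplacian is $F\mapsto4\sum r_j\langle F,H_j\rangle H_j$. Its eigenvalues are
\begin{equation}\label{Lap}
\lambda_\pm=20\pm4\sqrt{25-12s},\qquad0<\lambda_-<16<\lambda_+ .
\end{equation}
The coclosed combinations of the $I_j$ are the multiples of $\sum p_jI_j$, and this form has the Laplace eigenvalue $32$.

By comparing weights, we see that the three-forms of charge zero which correspond to $\Xi$ make up a space of dimension $28$. It is the sum of two subspaces preserved by $\ast d$:
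\[
\mathcal{E}_1=\operatorname{span}(\theta W_j,\ \cH\cB,\ I_jw_i),\qquad\mathcal{E}_2=\operatorname{span}(\cH\theta w_j,\ \theta U_j,\ \cH\cA,\ R_jw_i).
\]
Let $\mu\in[-4,0)$ for the rest of this section.

Consider first an eigenform in $\mathcal{E}_1$, with $\beta=\sum b_jW_j$. Equation (\ref{Curl}) gives $\mu\gamma=-\star d\beta$, so $\beta\neq0$, and
\[
d_jb_j=8\sum p_ib_i,\qquad\text{where }d_j:=32+\mu x_j-\mu^2>0 .
\]
This forces $\sum p_j/d_j=\frac18$. On the other hand, the Cauchy-Schwarz inequality shows that
\[
\sum\frac{p_j}{d_j}\geq\frac{16}{\sum p_jd_j}=\frac{16}{128-4\mu^2}>\frac18 .
\]
Hence there is no such eigenform.

We write an element of $\mathcal{E}_2$ as
\[
\alpha=\theta\sum_j(p_jF_jw_j+b_jU_j)+G\cA+2\sum_{(h,i,j)}\frac{g_{hj}}{p_h}R_jw_i,
\]
with $F_j,G\in\cH$ and $b_j,g_{hj}\in\R$. By (\ref{Curl}), the coefficients of $\ast d\alpha$ are
\begin{align}
\dot F_h&=x_iF_j+x_jF_i+4p_hG+4(g_{hi}H_i+g_{hj}H_j),\label{EqF}\\
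\dot g_{hj}&=p_i\big(p_h\langle F_h,H_j\rangle-b_i-b_j\big),\label{Eqg}\\
\dot b_j&=x_jb_j-2r_j\langle G,H_j\rangle-2p_i(g_{hi}+g_{hj})-2p_h(g_{ih}+g_{ij}),\label{Eqb}\\
\dot G&=\sum(p_jF_j-b_jH_j).\notag
\end{align}
The function $u$ of Lemma \ref{Types} is a multiple of $4G+\sum F_j$. The one-form $Y$ is a combination of the $I_j$, with coefficients proportional to $b_j-g_{hj}-g_{ij}$. We claim that there is no eigenform with $u=0$.

If $u=0$, then $Y=0$ by Lemma \ref{Types}, since $\mu^2-4<32$. Thus
\begin{equation}\label{27}
4G=-\sum F_j,\qquad b_j=g_{hj}+g_{ij}.
\end{equation}
After this substitution, (\ref{EqF}) and (\ref{Eqg}) define an endomorphism $A$ of the twelve-dimensional space of all $(F,g)$. Our eigenform is an eigenvector of $A$ on which the three linear forms $C_j=\dot b_j-\dot g_{hj}-\dot g_{ij}$ vanish. With $Z_1=g_{21}-g_{31}$, they are
\[
C_1=x_1b_1+(p_2-p_3)Z_1-p_2Z_2+p_3Z_3+\tfrac12r_1\langle F_1-F_2-F_3,H_1\rangle .
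\]
They are linearly independent, as the terms in $F$ show. Substituting (\ref{EqF}), (\ref{Eqg}) and using (\ref{NP}), we find
\[
C_j\circ A=-p_jC_j+p_hC_h+p_iC_i .
\]
So $A$ preserves the common kernel of the $C_j$. On the quotient it has the characteristic polynomial $\mu^3+4\mu^2-4s$.

The kernel of $A$ has dimension at least two. To see this, take real numbers $y_j$, put $p_jF_j=2y_jH_j$, and define $g$ by $\dot F=0$. Then $\dot g=0$ provided that $b_j=y_j-y_h-y_i$ for all $j$. The sum of the equations $\dot F_h=0$ reads $\sum b_jH_j=2\sum y_jH_j$, so this is only one linear condition on $y$. Altogether
\begin{equation}\label{Fact}
\det(\mu-A)=\mu^2(\mu^3+4\mu^2-4s)\,P(\mu,s),
\end{equation}
and our eigenvalue is a root of the polynomial $P$, which has degree seven in $\mu$.

We determine $P$ by interpolation. Assign the degrees $0$ to $F$ and $1$ to $g$. We then see that the coefficient of $\mu^{12-b}$ in $\det(\mu-A)$ has degree at most $b$ in the $p_j$. It is symmetric, and hence a polynomial in $s$ of degree at most $b/3$. It follows that $P$ has degree at most two in $s$. It also follows that (\ref{Fact}) holds for all complex solutions of (\ref{NP}).

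Suppose that $(p_1,p_2,p_3)=(p,\varrho,\varrho)$, and write $x=x_1$, $z=x_2$ and $H'=H_2-H_3$. Then $A$ splits into two blocks. The first acts on
\[
F_1=y_1H_1,\quad F_{2,3}=y_2H_1\pm y_3H',\quad(g_{12},g_{21},g_{23})=(g_{13},g_{31},g_{32})=(y_4,y_5,y_6).
\]
For the second we exchange $H_1$ and $H'$ and reverse the sign of $(g_{13},g_{31},g_{32})$. The two matrices are
\[
\begin{pmatrix}
-p&2z-2p&0&-4&0&0\\
z-\varrho&x-2\varrho&0&0&4&-2\\
0&0&-x&0&0&-2\\
-p\varrho&0&0&-2\varrho&0&-2\varrho\\
0&2\varrho^2&0&-\varrho&-2\varrho&-\varrho\\
0&-p\varrho&-3p\varrho&-p&-2p&-p
\end{pmatrix},
\]
\[
\begin{pmatrix}
-p&2z-2p&0&4&0&0\\
z-\varrho&x-2\varrho&0&0&0&-2\\
0&0&-x&0&4&-2\\
3p\varrho&0&0&0&0&0\\
0&0&2\varrho^2&\varrho&0&-\varrho\\
0&-3p\varrho&-p\varrho&p&0&-p
\end{pmatrix}.
\]
Put $t=\mu^2+2\mu$ and $t'=\mu^2+\frac23\mu$. For $(p,\varrho)=(2,1)$, their characteristic polynomials are
\[
\mu(t-4)(\mu+6)(t-48)\quad\text{and}\quad\mu(\mu+2)(t^2-72t+768).
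\]
For $(p,\varrho)=(\frac23,\frac53)$, they are
\[
\mu(t'-\tfrac{20}9)(\mu+10)(t'-\tfrac{80}3)\quad\text{and}\quad\mu(\mu+\tfrac{10}3)(t'-\tfrac{40}3)(t'-\tfrac{160}3).
\]

As the third point we take $(p_1,p_2,p_3)=(0,2+\I,2-\I)$, where $A$ is block triangular. The variables $g_{12},g_{13},g_{23},g_{32}$ contribute $\mu^3(\mu+4)$. The $H'$-components of the $F_j$ contribute $\mu^3+4\mu^2-20\mu+400$. The remaining five variables contribute $\mu^3(\mu+14)(\mu-6)$. We thus have
\begin{align*}
P(\mu,2)&=(\mu+6)(t-48)(t^2-72t+768),\\
P(\mu,\tfrac{50}{27})&=(\mu+10)(t'-\tfrac{40}3)(t'-\tfrac{80}3)(t'-\tfrac{160}3),\\
P(\mu,0)&=\mu^2(\mu+14)(\mu-6)(\mu^3+4\mu^2-20\mu+400),
\end{align*}
and therefore
\begin{align*}
P={}&\mu^7+12\mu^6-72\mu^5-(96+512s)\mu^4+(4880-1984s)\mu^3\\
&+(32256s-33600)\mu^2-103680s\mu+55296s^2(\mu-1).
\end{align*}
As a check, the degree bound says that the coefficients of $\mu^6,\dots,\mu^2$ are at most linear in $s$. The three evaluations agree with this.

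Now write $s=\frac{50}{27}+\frac4{27}\vartheta$ with $0<\vartheta<1$. Then
\[
P(\mu,s)=\vartheta P(\mu,2)+(1-\vartheta)P(\mu,\tfrac{50}{27})+55296\big(\tfrac4{27}\big)^2(1-\mu)\vartheta(1-\vartheta).
\]
For $\mu\in[-4,0)$ we have $t\leq8$ and $t'\leq\frac{40}3$. Hence $P(\mu,2)\leq-20480$ and $P(\mu,\frac{50}{27})\leq0$. The last summand is less than $6100\,\vartheta$. So $P(\mu,s)<0$, which proves our claim.

An eigenform in $\mathcal{E}_2$ is thus determined by $u\in\cH$. The function $\mu^2-2\mu-8$ is injective on $[-4,0)$ and at most $16$ there. By Lemma \ref{Types} and (\ref{Lap}), $u$ must belong to the simple eigenvalue $\lambda_-$. Together with (\ref{Roots}) we obtain:

\begin{Le}\label{Zero}
The sum of the eigenspaces with $\mu\in[-4,0)$ contains the trivial representation once, and the adjoint representation with charge zero at most once.
\end{Le}

\section{The space $N^{2,1}$}\label{Sec21}

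It remains to exclude the second case of Lemma \ref{Reduce}. We order the indices so that $n\sim(3,-2,-1)$. On the solutions of (\ref{NP}) with $p_2<p_3$, the ratio $n_2/n_3$ is larger than $2$ at $p_1=1.934$ and smaller than $2$ at $p_1=1.936$. Thus $p_1$ lies between these values, and
\[
0.782<p_2<0.786,\quad1.278<p_3<1.284,\quad r_1>1,\quad r_2>2.47,\quad r_3>1.51 .
\]
We describe a weight $\sum b_j\tau_j$ by the three numbers $\ell_1=\frac12(b_2-b_3)$, $\ell_2$, $\ell_3$. For example, $\rho_1=(1,-\frac12,-\frac12)$. After complex conjugation we may assume that $q>0$. By (\ref{MC}), $\delta$ then has $\ell_j=-qn_j/4$, so
\[
\delta=(-\tfrac32,1,\tfrac12),\qquad q=\frac{6r_1}{x_1}\in(3.45,3.48).
\]

We use the unitary coframe $z_j=a_j\zeta_j$ and the forms $\omega_j=a_j^2w_j$. Then $d_Hz_1=p_1\bar z_2\bar z_3$ and $d_H\omega_j=p_j\operatorname{Im}(z_1z_2z_3)$. For a function $F$ we write $d_HF=\sum(\partial_jF\,z_j+\bp_jF\,\bar z_j)$. These operators satisfy
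\begin{equation}\label{Comm}
\partial_j^\ast=-\bp_j,\qquad[\partial_i,\bp_j]=0\ \ (i\neq j),\qquad[\bp_1,\bp_2]=-p_3\partial_3 .
\end{equation}
Up to the factor $\sqrt{r_j}$, the operator $\partial_j$ is the raising operator of the $j$th root subalgebra $\mathfrak{su}(2)$. Let $F$ be a matrix coefficient of $V_{m,m'}$ with weight $\ell$ and $\|F\|=1$. There are numbers $S_j\geq|\ell_j|$ with
\begin{equation}\label{Ladder}
\begin{gathered}
\|\partial_jF\|^2=r_j(S_j-\ell_j),\qquad\|\bp_jF\|^2=r_j(S_j+\ell_j),\\
\sum S_j=\mathrm{Cas}-\tfrac23\sum\ell_j^2,
\end{gathered}
\end{equation}
where $\mathrm{Cas}=\frac13(m^2+mm'+m'^2)+m+m'$.

Let $\mathcal{E}$ be the finite-dimensional space of three-forms of charge $q$ which are highest weight vectors of type $V$. A horizontal form splits as $\gamma=\gamma_++\gamma_-$ with $\star\gamma_\pm=\pm\I\gamma_\pm$. Let $\mathcal{E}_+\subset\mathcal{E}$ consist of the horizontal forms with $\gamma_-=0$.

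Subtracting $(\I q)^{-1}d\beta$ makes $\alpha$ horizontal and does not change $\langle\ast d\alpha,\alpha\rangle$. On horizontal forms this expression equals $q\|\gamma_-\|^2-q\|\gamma_+\|^2$. Hence $\ast d$ has exactly $\dim\mathcal{E}_+$ negative eigenvalues on $\mathcal{E}$. They are all smaller than $-4$ if the form
\begin{align*}
Q(\alpha)&=\langle\ast d\alpha,\alpha\rangle+4\|\alpha\|^2\\
&=\langle(4+\Theta)\beta,\beta\rangle+(4-q)\|\gamma_+\|^2+(4+q)\|\gamma_-\|^2+2\Re\langle\star d_H\gamma,\beta\rangle
\end{align*}
is negative definite on some subspace of dimension $\dim\mathcal{E}_+$. We will find such a subspace.

All weights of the representations in question satisfy $|\ell_j|\leq\frac32$. Therefore an element of $\mathcal{E}_+$ has the form
\[
\gamma=Bz_1(\omega_2-\omega_3)+A_2\bar z_2(\omega_3+\omega_1)+A_3\bar z_3(\omega_1+\omega_2)+E\bar z_2z_3z_1+G\bar z_1\bar z_2\bar z_3 .
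\]
The weights of $B,A_2,A_3,E,G$ are, in this order,
\[
(-\tfrac12,\tfrac12,0),\quad(-1,0,1),\quad(-1,\tfrac32,-\tfrac12),\quad(-\tfrac12,-1,\tfrac32),\quad(-\tfrac32,1,\tfrac12).
\]

\underline{$\dim V=3$:} Only $B$ can occur, so $\dim\mathcal{E}_+\leq1$. If it occurs, we take $\beta=Fz_1\bar z_2$ with $F\neq0$ of weight $(0,-\frac12,\frac12)$. Then $\Theta\beta=-x_3\beta$ and
\[
d_H\beta=2\I\,\partial_2F\,z_1\omega_2+\bp_3F\,\bar z_3z_1\bar z_2 .
\]
Thus $\|(d_H\beta)_+\|^2=r_2\|\beta\|^2$ and $\|(d_H\beta)_-\|^2=(r_2+2r_3)\|\beta\|^2$. The minimum of $Q(\theta\beta+\gamma)$ over all $\gamma$ is
\[
\Big(4-x_3-\frac{r_2}{4-q}-\frac{r_2+2r_3}{4+q}\Big)\|\beta\|^2<(4.89-4.49-0.73)\|\beta\|^2<0 .
\]

\underline{$\dim V\in\{6,15\}$:} The eigenvalues of $\Theta$ are the $\pm x_j$ and those of a trace-free symmetric $3\times3$-matrix of squared norm $2\sum x_j^2=24$. Hence $\Theta\leq4$. For $\gamma\in\mathcal{E}_+$ it follows that
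\[
Q\big(\gamma-\tfrac18\theta\star d_H\gamma\big)\leq(4-q)\|\gamma\|^2-\tfrac18\|d_H\gamma\|^2 .
\]
It suffices to show that $\|d_H\gamma\|^2\geq5\|\gamma\|^2$. We have
\[
\tfrac14\|\gamma\|^2=\|B\|^2+\|A_2\|^2+\|A_3\|^2+2\|E\|^2+2\|G\|^2 .
\]
Put $e_j=4-2p_j$ and $T_j(F)=\|\partial_jF\|^2+\|\bp_jF\|^2$. We expand $d_H\gamma$ and integrate the mixed terms by parts with the help of (\ref{Comm}). The result is
\begin{align*}
\tfrac14\|d_H\gamma\|^2={}&2\|\bp_1B\|^2+T_2(B)+T_3(B)+(p_2-p_3)^2\|B\|^2\\
&+\sum_{j=2,3}\big(2\|\partial_jA_j\|^2+T_1(A_j)+T_{5-j}(A_j)+(4-p_j)^2\|A_j\|^2\big)\\
&+4\big(\|\bp_1E\|^2+\|\partial_2E\|^2+\|\bp_3E\|^2\big)+4\sum_{j=1}^3\|\partial_jG\|^2+24\|G\|^2\\
&-2e_3\Re\langle\partial_3B,A_2\rangle-2e_2\Re\langle\partial_2B,A_3\rangle+4e_2\Re\langle A_2,\I\partial_2E\rangle\\
&-4\sum_{j=2,3}e_j\Re\langle\I\partial_jA_j,G\rangle .
\end{align*}
We absorb the mixed terms into $\|\partial_3B\|^2$, $\|\partial_2B\|^2$, $4\|\partial_2E\|^2$ and $2\|\partial_jA_j\|^2$. Since $\sum e_j^2=8$, this leaves
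\begin{align*}
\tfrac14\|d_H\gamma\|^2\geq{}&2\|\bp_1B\|^2+\|\bp_2B\|^2+\|\bp_3B\|^2+4\|\bp_3E\|^2+4\|\partial_1G\|^2+8\|G\|^2\\
&+\sum_{j=2,3}\big(T_1(A_j)+T_{5-j}(A_j)+((4-p_j)^2-8)\|A_j\|^2\big).
\end{align*}
Now apply (\ref{Ladder}). As $\mathrm{Cas}\geq\frac{10}3$, the terms in $B$ are at least
\[
\big(r_2+\tfrac32(\mathrm{Cas}-\tfrac43)\big)\|B\|^2\geq5\|B\|^2 .
\]
By $S_j\geq|\ell_j|$, the other terms are at least $7\|A_2\|^2+8\|A_3\|^2+18\|E\|^2+20\|G\|^2$. This is the required estimate.

We can now combine this with Lemmas \ref{Reduce} and \ref{Zero} and with (\ref{Lap}).

\begin{Th}\label{Spectrum}
Let $N^{k,l}$ be generic, and equip it with $\varphi^+$ or $\varphi^-$. Then $\nu(N)\leq9$ and $\nu_0(N)\geq8$. The eigenforms in $\Lambda^3_{27}$ with an eigenvalue in $[-4,0)$ are the multiples of a single $SU(3)$-invariant form.
\end{Th}

\begin{Rem}
For the normal homogeneous links, eigenvalue problems of this kind were solved with Casimir operators by Alexandrov and Semmelmann \cite{AS} and by Lehmann \cite{Leh2}. The root $\mu=-4$ of $P(\mu,\frac{50}{27})$ matches the infinitesimal deformations of $N^{1,1}$ found in \cite{AS}. In particular, our bound is sharp in the limit $l/k\rightarrow1$.
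\end{Rem}

\section{The asymptotically conical metrics}\label{SecClass}

Let $(M,\Omega)$ be an asymptotically conical Spin($7$)-orbifold with link $(N^{k,l},\varphi)$, where $\varphi=\varphi^\pm$. By Theorems \ref{Inherit} and \ref{Spectrum}, $SU(3)$ acts on $M$ with principal orbit $N^{k,l}$. The orbit space is $[0,\infty)$. Let $t$ be the distance from the non-principal orbit. We keep the form $\theta$ and the numbers $n_j$ which belong to $\varphi$. Then
\[
\Omega=dt\wedge\varphi_t+\psi_t,
\]
where $\varphi_t$ is given by (\ref{Phi}) with $f\theta$ in place of $\theta$. The functions $a_j(t)$ and $f(t)$ are positive, because one orbit is close to $\varphi$ after rescaling. With $x_j=fn_j/a_j^2$, the equation $\partial_t\psi_t=d\varphi_t$ becomes the system of \cite{Rei}:
\begin{equation}\label{ODE}
(\log a_j^2)'=2(p_1+p_2+p_3)-4p_j+x_j,\qquad(\log f)'=-\tfrac12(x_1+x_2+x_3).
\end{equation}

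The hypersurfaces $\Sigma_c$ of Section \ref{SecAC} are orbits. The behavior of their shape operators shows that $t(\log a_j)'$ and $t(\log f)'$ tend to $1$. By (\ref{ODE}), every limit point of $(tp_j,tx_j)$ solves (\ref{NP}), with the given direction of $n$. There is only one such solution. Hence $t^{-3}\varphi_t\rightarrow\varphi$.

The mean curvature of the orbits does not increase with $t$ and is positive for large $t$. So the non-principal orbit is not a minimal hypersurface, and it must have a smaller dimension. By \cite[Lemma 4.2]{Rei}, its isotropy group is the maximal torus or one of the three subgroups $U(2)$ containing it. In the first case, only $f$ tends to zero as $t\rightarrow0$. This contradicts
\[
(1/f)'=\tfrac12\sum n_j/a_j^2 .
\]
In the second case, $f$ and exactly one $a_j$ tend to zero, and the same equation shows that $n_j<0$. We then say that $M$ has \emph{type} $j$. By the same lemma of \cite{Rei}, $M$ is the bundle $M^b$, where $b$ is the absolute value of the $j$th entry of $(k,l,-k-l)$. Thus $M$ is $M^k$ or $M^l$ if $\varphi=\varphi^+$, and $M^{k+l}$ if $\varphi=\varphi^-$.

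We still have to count the solutions. Write
\[
\psi_t=\sum_jX_jw_hw_i-X_0\theta\cB,\qquad X_j=a_h^2a_i^2,\qquad X_0=fa_1a_2a_3 .
\]
Put $v=f(a_1a_2a_3)^2$, and use $T=\int_0^tv\,dt$ as the parameter. Then
\begin{equation}\label{Grad}
\frac{d\psi}{dT}=d\Big(\frac{\varphi_t}{v}\Big),\qquad\frac{\varphi_t}{v}=\sum_j\frac{\theta w_j}{X_j}+\frac{\cA}{X_0}.
\end{equation}
For a solution of type $j$, we have $X_j>0$ at $T=0$, while the other three coefficients vanish. The cone is a solution $\psi_C$ for which all four vanish at $T=0$. Let $r$ be its radius, considered as a function of $T$.

In the variables $X/\sqrt T$ and $\log T$, the system (\ref{Grad}) is autonomous and the cone is a fixed point. The linearization is $r\partial_r\chi=-d\ast\chi$. By Subsection \ref{Trivial}, its solutions are $r^{-\mu}\chi_\mu$ with $\mu\in\{\mu_1,\mu_2,\mu_3,4\}$. As $\mu\neq-4$, the fixed point is hyperbolic.

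Our solutions converge to this point, and hence do so exponentially in $\log T$. The difference of two of them solves a linear system whose coefficients converge exponentially. By Levinson's theorem \cite[Chapter 3.8]{CL}, it is a combination of solutions asymptotic to the $r^{-\mu}\chi_\mu$. The exponent $\mu_1<-4$ cannot occur. So each solution has a coefficient $c\in\R$ with
\[
\psi-\psi_C=c\,r^{-\mu_2}\chi_{\mu_2}+o(r^{-\mu_2}).
\]
If two solutions have the same $c$, their difference is $O(r^{-\mu_3})$ and tends to zero. Rescaling lengths by $\Lambda$ multiplies $c$ by $\Lambda^{4+\mu_2}$.

\begin{Le}\label{Compare}
Let $\psi$ and $\tilde\psi$ be solutions as above with the same link, where the cone is allowed. If they have the same coefficient $c$, they are equal.
\end{Le}

\begin{proof}
Since $H^4(N,\R)=0$, we can write $\psi-\tilde\psi=d\eta$. Let
\[
W(T)=\int_N\eta\wedge d\eta\ \Big/\int_N\theta w_1w_2w_3 .
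\]
This is a quadratic form in the differences $Y_b=X_b-\tilde X_b$, so $W(T)\rightarrow0$ as $T\rightarrow\infty$. From (\ref{Grad}) and $\cA\cB=4w_1w_2w_3$ we obtain
\[
\frac{dW}{dT}=-2\Big(\frac{4Y_0^2}{X_0\tilde X_0}+\sum_j\frac{Y_j^2}{X_j\tilde X_j}\Big)\leq0 .
\]

At $T=0$ we have $Y_0=0$. We can then take $\eta=\theta\sum\beta_jw_j+g\cA$ with $\sum\beta_j=0$. By (\ref{MC}), $Y_j-2n_j\beta_j$ does not depend on $j$, and $W=\sum\beta_jY_j$. This gives
\[
W(0)\sum n_j^2=-n_1(Y_2-Y_3)^2-n_2(Y_3-Y_1)^2-n_3(Y_1-Y_2)^2 .
\]
If only one $Y_j$ can be non-zero, the right-hand side is $n_jY_j^2\leq0$. Otherwise the types differ, say they are $2$ and $3$. Then $n_2,n_3<0$, $Y_1=0$ and $Y_2Y_3<0$. The right-hand side equals
\[
n_3Y_3^2+n_2Y_2^2+2n_1Y_2Y_3<0 .
\]
So $W$ is non-increasing, $W(0)\leq0$ and $W(\infty)=0$. Hence $W$ is constant, and all $Y_b$ vanish.
\end{proof}

Comparison with the cone shows that $c\neq0$. After rescaling we may assume that $c=\pm1$. For each link there are therefore at most two asymptotically conical orbifolds up to scale.

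For the existence we quote Chi \cite{Chi}; see also \cite[Section 1.1]{CS}. He proves that each of $M^k$, $M^l$ and $M^{k+l}$ carries a complete $SU(3)$-invariant Spin($7$)-metric asymptotic to the cone over an invariant nearly parallel $G_2$-structure. By the above, the link is $\varphi^+$ for the first two and $\varphi^-$ for the third. The orbifold $M^b$ is a manifold only for $b=1$. With Remark \ref{Tangent}, we arrive at our main result.

\begin{Th}\label{Main}
Let $k>l\geq1$ be coprime.
\begin{enumerate}
\item Every asymptotically conical Spin($7$)-orbifold with link $(N^{k,l},\varphi^\pm)$ is $SU(3)$-invariant and of cohomogeneity one.
\item For $\varphi^+$ there are exactly two such orbifolds up to isomorphism and scale, namely Chi's metrics on $M^k$ and $M^l$. For $\varphi^-$ there are at most two, and the underlying orbifold is $M^{k+l}$.
\item The cone over $(N^{k,l},\varphi^-)$ is not a tangent cone at infinity of any complete Spin($7$)-manifold. The same holds for $(N^{k,l},\varphi^+)$ if $l\geq2$.
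\item Up to isomorphism and scale, there is exactly one complete Spin($7$)-manifold which has the cone over $(N^{k,1},\varphi^+)$ as a tangent cone at infinity. It is Chi's metric on the $\R^4$-bundle $M^1$ over $\mathbb{CP}^2$.
\end{enumerate}
\end{Th}

\begin{Rem}
\begin{enumerate}
\item The existence of the metrics is due to Reidegeld \cite{Rei} near the singular orbit and to Chi \cite{Chi} globally. The quadratic form $W$ is the one for which Hitchin \cite{Hit} showed that the evolution equation is a gradient flow.
\item We have not decided whether $M^{k+l}$ carries a second asymptotically conical metric, for which $c$ would have the opposite sign.
\item On $N^{1,0}$ there are small charges which our estimates do not exclude. On the proper $N^{1,1}$ the eigenvalue $-4$ occurs. These two cases need further arguments.
\end{enumerate}
\end{Rem}

\end{document}
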